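\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{ex}{Example}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\pro}{\noindent {\bf Proof. }}
\newcommand{\finpro}{\hfill $\Box$\medskip}

\title{Mott's law for a random walk in a random environment:\\
universal constant and quasi-polynomial prefactor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

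\begin{abstract}
We study the diffusion matrix $D(\beta)$ of the variable range hopping walk on a stationary point process in $\RR^d$, $d\geq 2$, with independent energy marks. Under a concentration hypothesis on the number of points in large cubes, we prove Mott's law $\ln D(\beta)\sim-\kappa\beta^\gamma$, with a constant $\kappa$ that depends on the point process only through its intensity. Examples show that neither ergodicity nor exponential concentration is sufficient. For the Poisson process we prove $\ln D(\beta)=-\kappa\beta^\gamma+O(\ln^2\beta)$. The main step is a finite-size criterion for site percolation which operates at a quasi-polynomial scale. It rests on the Kozma--Nitzan gluing inequality, and also shows that the critical one-arm probability on $\ZZ^d$ is at most $\exp(-c\sqrt{\ln n})$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Main result}

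We begin with the model, which is that of Faggionato, Schulz-Baldes and Spehner \cite{FSS}. Let $\hat\xi$ be a stationary simple point process on $\RR^d$, $d\geq2$, with law $\hat\Pp$. Put $C_N=[-N/2,N/2]^d$ and $\rho_j=\EE(\hat\xi(C_1)^j)$, and suppose that the intensity $\rho=\rho_1$ is positive. The points $x\in\hat\xi$ carry independent energies $E_x\in[-1,1]$ with law $\nu$. We write $\xi$ for the marked configuration, $S_x\xi$ for $\xi$ seen from $x$, and $\Pp_0$ for the Palm distribution. At inverse temperature $\beta$, a particle jumps from $x$ to $y\neq x$ at rate $c_{x,y}=e^{-\vartheta(x,y)}$, where the {\it cost} of the jump is
$$
\vartheta(x,y)\;=\;|x-y|+\beta\,u(E_x,E_y)\;,\qquad u(E,E')\;=\;|E|+|E'|+|E-E'|\;.
$$
Our object is the symmetric matrix $D=D(\beta)$ given by
\begin{equation}\label{eq-var}
(a\cdot Da)\;=\;\inf_{f\in L^\infty(\Pp_0)}\;\EE_{\Pp_0}\sum_{x\in\hat\xi}c_{0,x}\,\bigl(a\cdot x+f(S_x\xi)-f(\xi)\bigr)^2\;,\qquad a\in\RR^d\;.
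\end{equation}
If $\hat\Pp$ is ergodic, $\rho_{12}<\infty$ and $\nu$ is not a Dirac measure, then $D$ is the covariance of the Brownian scaling limit of the walk \cite[Theorem 2]{FSS}. It also gives the conductivity of the associated resistor network \cite{Fa1}. Only formula (\ref{eq-var}) is used below.

On the energies we assume that, for some $\alpha>-1$ and $c_\pm\geq0$ with $c_++c_->0$,
\begin{equation}\label{eq-nu}
\lim_{E\downarrow0}\frac{\nu([0,E])}{E^{1+\alpha}}\;=\;c_+\;,\qquad
\lim_{E\downarrow0}\frac{\nu([-E,0])}{E^{1+\alpha}}\;=\;c_-\;.
\end{equation}
By symmetry we may take $c_+>0$. Mott's exponent is $\gamma=(1+\alpha)/(1+\alpha+d)$.

Let $\mu$ be the measure on $\RR$ with $\mu([0,E])=c_+E^{1+\alpha}$ and $\mu([-E,0])=c_-E^{1+\alpha}$. Take a Poisson process on $\RR^d\times\RR$ with intensity $\lambda\,dx\,\mu(dE)$, and join $(x,E)$ to $(x',E')$ whenever $|x-x'|+u(E,E')\leq\kappa$. Let $\kappa(\lambda)$ be the infimum of those $\kappa$ for which this graph has an infinite component. Comparison with the Boolean model and scaling give
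\begin{equation}\label{eq-scaling}
\kappa(\lambda)\;=\;\kappa(1)\,\lambda^{-1/(1+\alpha+d)}\;\in\;(0,\infty)\;.
\end{equation}

The two hypotheses on the point process are one-sided bounds on its density. We call $\varepsilon_N$ {\it superexponentially small} in $N$ if $N^{-1}\ln\varepsilon_N\to-\infty$.

\medskip
\noindent (L$_\lambda$) {\it The probability $\hat\Pp(\hat\xi(C_N)<\lambda N^d)$ is superexponentially small in $N$.}

\medskip
\noindent (U$_\lambda$) {\it The probability $\hat\Pp(\hat\xi(C_N+Nz)>\lambda N^d\ \,\forall z\in I)$ is superexponentially small in $N$, uniformly in the sets $I\subset\ZZ^d$ with $|I|\geq N$.}

\begin{theo}\label{theo-Mott}
Let $d\geq2$, $\rho_3<\infty$, and let $\nu$ satisfy {\rm (\ref{eq-nu})}.

\noindent{\rm (i)} As $\beta\to\infty$,
$$
D\geq e^{-(\kappa(\lambda)+o(1))\beta^\gamma}\,{\bf 1}_d\quad\text{under {\rm (L$_\lambda$)}}\;,\qquad
D\leq e^{-(\kappa(\lambda)+o(1))\beta^\gamma}\,{\bf 1}_d\quad\text{under {\rm (U$_\lambda$)}}\;.
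$$
In particular, if {\rm (L$_\lambda$)} holds for all $\lambda<\rho$ and {\rm (U$_\lambda$)} for all $\lambda>\rho$, then
\begin{equation}\label{eq-Mott}
\lim_{\beta\to\infty}\;\beta^{-\gamma}\,\ln(a\cdot Da)\;=\;-\kappa(\rho)\qquad\text{for every }a\neq0\;.
\end{equation}

\noindent{\rm (ii)} Let $\hat\xi$ be a Poisson process, and suppose that near $0$ the measure $\nu$ has a density $1+O(|E|^{(1+\alpha)/d})$ with respect to $\mu$. Then there is $C<\infty$ such that, for all large $\beta$,
\begin{equation}\label{eq-prefactor}
e^{-C\ln^2\beta}\;e^{-\kappa(\rho)\beta^\gamma}\;{\bf 1}_d\;\leq\;D\;\leq\;e^{C\ln^2\beta}\;e^{-\kappa(\rho)\beta^\gamma}\;{\bf 1}_d\;.
\end{equation}
\end{theo}

The lower bound of \cite{FSS} has an unspecified constant in the exponent. It was proved under either of two hypotheses. The first, (H1), is a deterministic lower bound $\rho'$ on the density in large cubes, and it implies (L$_{\rho'}$). The second, (H2), is a mixing condition. We check in Appendix~\ref{app-mixing} that it implies all the hypotheses for (\ref{eq-Mott}).

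These hypotheses also hold whenever $\hat\Pp(|\hat\xi(C_N)-\rho N^d|>\varepsilon N^d)$ is superexponentially small for each $\varepsilon>0$. By Chernoff's bound, this covers determinantal processes, as well as lattices and quasicrystals of uniform density together with their independent thinnings.

Some such hypothesis is necessary. Section~\ref{sec-examples} gives an ergodic process with exponential concentration for which $D$ is degenerate at every temperature. It also gives an ergodic Delone set, which satisfies (H1), for which (\ref{eq-Mott}) fails.

One expects the true prefactor in (\ref{eq-prefactor}) to be a power of $\beta$. We do not prove this. The extra logarithm is lost in the pigeonhole argument of Section~\ref{sec-seeds}.

\subsection{Physical discussion and earlier work}

The walk describes phonon-assisted transport between localized states \cite{MA,SE}. Ambegaokar, Halperin and Langer \cite{AHL} argued that, at low temperature, the conductivity is set by the smallest cost at which the allowed jumps percolate. The sites that matter then form a very sparse thinning of $\hat\xi$. It is therefore natural to expect, as noted in \cite{FSS}, that the Poisson process governs the limit for a wide class of media.

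After the lower bound of \cite{FSS}, Faggionato and Mathieu \cite{FM} proved an upper bound with the same exponent $\gamma$ and a different constant. Faggionato \cite{Fa2} then proved (\ref{eq-Mott}) for the Poisson process, when $\nu$ is an exact power law near $0$, either one-sided or symmetric. Her proof uses crossing estimates obtained with Mimun \cite{FMi} and with Hartarsky \cite{FH}. For other point processes, \cite{Fa2} gives conditional bounds, predicts the constant, and leaves its derivation open. Theorem~\ref{theo-Mott}(i) establishes this universality. Theorem~\ref{theo-Mott}(ii) reduces the error in $\ln D$ from $o(\beta^\gamma)$ to $O(\ln^2\beta)$.

The prefactor is sensitive to percolation at distance $\varepsilon\approx\beta^{-\gamma}$ from criticality. The best bound we know on the correlation length in general dimension is $\exp(C\varepsilon^{-2})$, proved for bond percolation on $\ZZ^d$ by Duminil-Copin, Kozma and Tassion \cite{DKT}. A bound of this form is too weak for (\ref{eq-prefactor}). We prove the bound $\exp(C\ln^2\varepsilon)$ for a class of site models.

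Our main outside input is the gluing inequality conjectured by Kozma and Nitzan \cite{KN}, who showed that it implies $\theta(p_c)=0$. It was proved in 2026 in several forms \cite{Led,OAI,BR}; see also \cite{Gou}. We use the hypergraph form of \cite{OAI}. The rate of decay of the critical one-arm probability derived from it so far is $\exp(-c\log^*n)$, according to \cite[Section 10.1]{Is}. Corollary~\ref{coro-Zd} below improves this rate.

\subsection{Overview}

In Section~\ref{sec-discrete} space and energy are discretized. This gives a site percolation model whose range and inverse probabilities are bounded by a parameter $Q$, a power of the inverse mesh. Theorem~\ref{theo-perc} states that if the origin reaches distance $\exp(C\ln^2Q)$ with probability $1/Q$, then long tubes are crossed with high probability.

Section~\ref{sec-perc} proves this. The scheme of shells, seeds and steering goes back to Grimmett and Marstrand \cite{GM}, and its combination with gluing to \cite{KN,OAI}. In those works a seed is a fully open box, which is exponentially costly. Here a seed is a vertex which, given the configuration in a surrounding cube, is very likely to be connected far away. Such seeds cost only a power of $Q$.

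Two new arguments make these seeds usable. A mass transport shows that they can be reached from a distance (Lemma~\ref{lem-reach}). An entropy estimate extends the gluing inequality to seeds that are certified by different cubes (Lemma~\ref{lem-entropy}).

Section~\ref{sec-bounds} deduces Theorem~\ref{theo-Mott}, and Section~\ref{sec-examples} contains the examples. Two routine arguments are placed in the appendices. The letters $c,C$ denote positive constants which may change from line to line.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The discretized medium}\label{sec-discrete}

\subsection{A site percolation model}

Let $k\geq1$ be an integer and let $0\in\Mm\subset\ZZ\cap[-k/2,k/2]$. Two distinct vertices $(z,m)$ and $(z',m')$ of $\ZZ^d\times\Mm$ are adjacent if
$$
|z-z'|+u(m,m')\;\leq\;k\;.
$$
The vertices are open independently, $(z,m)$ with probability $p_m$. For an integer $Q$, the model is called {\it $Q$-regular} if $k<Q$ and $p_m\geq1/Q$ for all $m\in\Mm$.

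We write $z$ for the {\it base vertex} $(z,0)$. It is adjacent to all other vertices $(z,m)$, and to all other base vertices within distance $k$. A subset of $\RR^d$ also stands for the set of all vertices above it. The event $A\lr B$ means that a path of open vertices, possibly a single one, joins $A$ to $B$. The $\sigma$-algebra of the states in $A$ is $\Ff_A$. With $\La_r=[-r,r]^d$, set
$$
\pi(r)\;=\;\PP(0\lr\La_r^c)\;,\qquad\bar\pi(r)\;=\;\PP(\{0\}\times\Mm\lr\La_r^c)\;.
$$
Harris' inequality gives $\pi\geq p_0\bar\pi$. A {\it crossing} of the tube $T(n,W)=(0,n]\times[-W,W]^{d-1}$ is an open path in it from $\{x_1\leq k\}$ to $\{x_1>n-k\}$.

\begin{theo}\label{theo-perc}
There are $C_1$ and $Q_0$, depending only on $d\geq 2$, such that the following holds for every $Q$-regular model with $Q\geq Q_0$. Let $L=L(Q)=\lceil\exp(C_1\ln^2Q)\rceil$, and let $n\geq W\geq L$ be integers.

\noindent{\rm (i)} If $\pi(L)\geq1/Q$, then $T(n,W)$ has a crossing with probability at least $1-ne^{-W/L}$.

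\noindent{\rm (ii)} If $\pi(r)\geq1/Q$ for all $r$ and $n=W^{21d^2}$, then with probability at least $1-e^{-W}$ any two crossings of $T(n,W)$ are connected in $T(n,2W)$.
\end{theo}

The proof is given in Section~\ref{sec-perc}. We first draw the consequences that we need.

\subsection{The near-critical regime}

A superscript $(\sigma)$ refers to the sprinkled parameters $p^{(\sigma)}_m=1-(1-p_m)e^{-\sigma}$. The next lemma is the argument of Duminil-Copin and Tassion \cite{DT}.

\begin{lemma}\label{lem-DT}
Let $r\geq k$ be an integer and $0<\sigma\leq1$. Then either $\bar\pi(n)\leq2^{-\lfloor n/2r\rfloor}$ for all $n$, or $\bar\pi^{(\sigma)}(r)\geq\sigma/3$.
\end{lemma}

\pro Put $O=\{0\}\times\Mm$. For a vertex set $O\subset S\subset\La_r$, let $\varphi(S)$ be the expected number of vertices outside $S$ that have a neighbor connected to $O$ in $S$. Suppose that $\varphi(S)\leq1/2$ for some $S$. Cutting a path at its first vertex outside $S$ and using the BK inequality gives $\bar\pi(n+2r)\leq\bar\pi(n)/2$. This is the first alternative.

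Otherwise $\varphi^{(\tau)}(S)>1/2$ for all $S$ and all $\tau\geq0$. By Russo's formula, $\frac{d}{d\tau}\bar\pi^{(\tau)}(r)$ is the expected number of closed pivotal vertices. Let ${\cal S}$ be the set of vertices of $\La_r$ having no neighbor connected to $\La_r^c$. The event $\{{\cal S}=S\}$ is independent of $\Ff_S$. If $O\subset S$, then on this event all vertices counted by $\varphi^{(\tau)}(S)$ are closed and pivotal. If $O\not\subset{\cal S}$ and $O\nlr\La_r^c$, then some vertex of $O$ is closed and pivotal. Hence the derivative is at least $(1-\bar\pi^{(\tau)}(r))/2$, and $\bar\pi^{(\sigma)}(r)\geq1-e^{-\sigma/2}$.
\finpro

\begin{prop}\label{prop-near}
Consider a $Q$-regular model with $Q\geq Q_0$.

\noindent{\rm (i)} If $p^{(\sigma)}$ does not percolate for some $\sigma>0$, then $\pi(L(Q))<1/Q$.

\noindent{\rm (ii)} If $p^{(2/Q)}$ does not percolate, then $\bar\pi(n)\leq2^{-\lfloor n/2L(Q^3)\rfloor}$ for all $n$.

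\noindent{\rm (iii)} If $p$ percolates, then $\pi^{(1/Q)}(r)\geq Q^{-3}$ for all $r$.
\end{prop}

\pro (i) The second alternative of Lemma~\ref{lem-DT} fails for large $r$, so $\bar\pi$ decays exponentially. The crossing probability of $T(n,n)$ then tends to $0$, and Theorem~\ref{theo-perc}(i) gives the claim.

(ii) Apply (i) to $p^{(1/Q)}$, with $Q^3$ in place of $Q$. This gives $\bar\pi^{(1/Q)}(L(Q^3))<Q^{-2}\leq1/(3Q)$. So the first alternative holds with $r=L(Q^3)$.

(iii) The first alternative fails for every $r$, and $\pi^{(1/Q)}\geq\bar\pi^{(1/Q)}/Q$.
\finpro

\begin{coro}\label{coro-Zd}
For site percolation on $\ZZ^d$, $d\geq2$, one has $\pi(n)\leq\exp(-c\sqrt{\ln n})$ at $p=p_c$. At $p=p_c-\varepsilon$, with $\varepsilon$ small, one has $\pi(n)\leq2^{-\lfloor n\exp(-C\ln^2\varepsilon)\rfloor}$.
\end{coro}

\pro Take $k=1$ and $\Mm=\{0\}$. Letting $p\uparrow p_c$ in (i) gives $\pi(L(Q))\leq1/Q$ at $p_c$ for all large $Q$. For the second claim use (ii) with $Q=\lceil3/\varepsilon\rceil$.
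\finpro

\subsection{Link to the Poisson graph}

For a mesh $h>0$ put $\mu_m=\mu([hm,h(m+1)))$. Let ${\sf M}(\lambda,h,k)$ be the model with
$$
\Mm\;=\;\{m\,:\,2|m|\leq k,\ \mu_m>0\}\;,\qquad p_m\;=\;1-\exp(-\lambda h^d\mu_m)\;.
$$
It records which of the cells $h((z,m)+[0,1)^{d+1})$ are occupied by the Poisson process defining $\kappa(\lambda)$. For points $(x,E)$ and $(x',E')$ in the cells of $(z,m)$ and $(z',m')$,
\begin{equation}\label{eq-round}
\Bigl|\;|x-x'|+u(E,E')-h\bigl(|z-z'|+u(m,m')\bigr)\Bigr|\;\leq\;(\sqrt d+3)\,h\;.
\end{equation}
Since $u(m,m')\geq2|m|$, marks with $2|m|>k$ would only add isolated vertices.

\begin{prop}\label{prop-link}
Let $\lambda$ range over a compact subset of $(0,\infty)$. There is an integer $C_0$ such that the following holds for small $h$, with $k_\pm=\lfloor\kappa(\lambda)/h\rfloor\pm C_0$ and $L_h=\exp(C_0\ln^2h)$.

\noindent{\rm (i)} In ${\sf M}(\lambda,h,k_-)$ one has $\bar\pi(n)\leq2^{-\lfloor n/L_h\rfloor}$ for all $n$.

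\noindent{\rm (ii)} In ${\sf M}(\lambda,h,k_+)$, let $W\geq L_h$ be an integer and $n=W^{21d^2}$. With probability at least $1-4ne^{-W/L_h}$, both $T(n,W)$ and $T(n,W)+ne_1$ have crossings, and all these crossings are connected in $T(2n,2W)$.
\end{prop}

\pro By (\ref{eq-scaling}) and (\ref{eq-round}), for $C_0$ large the model ${\sf M}(\lambda(1+h),h,k_-)$ does not percolate, while ${\sf M}(\lambda(1-h),h,k_+)$ does. In these models $\mu_m\geq h^C$. So for a suitable $Q\leq h^{-C}$ all models involved are $Q$-regular, and $2/Q\leq\lambda h^{d+1}\mu_m$ for all $m$. Sprinkling by $2/Q$ is therefore dominated by adding $\lambda h$ to the intensity.

Now (i) follows from Proposition~\ref{prop-near}(ii). By Proposition~\ref{prop-near}(iii), Theorem~\ref{theo-perc} applies to ${\sf M}(\lambda,h,k_+)$ with $Q^3$ in place of $Q$. Use its first part for $T(2n,W)$ and its second part for the two halves.
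\finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Percolation estimates}\label{sec-perc}

This section proves Theorem~\ref{theo-perc}. Constants depend only on $d$, and $Q$ is taken large in terms of $d$.

\subsection{The gluing inequality and an extension}

In percolation on a finite hypergraph, the hyperedges are open independently, with arbitrary probabilities in $[0,1]$, and an open hyperedge connects all of its nodes. We quote \cite[Proposition 2.1]{OAI}: for a node $o$ and node sets $A\neq\emptyset$ and $T$,
$$
\PP(o\lr A,\ o\lr T)\;\geq\;\PP(o\lr A)\,\min_{a\in A}\PP(a\lr T)\;.
$$

\begin{lemma}\label{lem-glue}
Consider independent site percolation on a finite graph, with arbitrary probabilities in $[0,1]$. Let $O,A,T$ be vertex sets with $\PP(a\lr T)\geq q$ for all $a\in A$, where $q\in[0,1]$. Then
$$
\PP(O\lr T)\;\geq\;q\,\PP(O\lr A)\qquad\text{and}\qquad\PP(O\lr A,\ O\nlr T)\;\leq\;1-q\;.
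$$
\end{lemma}

\pro We use the incidence construction of \cite[Corollary 2.3]{OAI}, with one extra node $o$. Take a node $v^*$ for each vertex $v$ and a node for each edge. The hyperedge of $v$ is open when $v$ is. It consists of $v^*$, the edges at $v$, and also $o$ if $v\in O$. Then $o\lr v^*$ if and only if $O\lr v$, and $a\lr T$ implies $a^*\lr T^*$. Hence $\PP(O\lr A,\,O\lr T)\geq q\,\PP(O\lr A)$, which gives both claims.
\finpro

The lemma remains available after conditioning on the states in a fixed set of vertices. We need a version in which each vertex of $A$ comes with its own conditioning. One cannot simply condition on everything at once, because the vertices that $O$ reaches might be exactly those which the additional information makes unreliable. We avoid this by revealing only a sparse random selection.

\begin{lemma}\label{lem-entropy}
In the setting of Lemma~\ref{lem-glue}, let $K_1,K_2,\dots$ be disjoint vertex sets with $n$ vertices in total, and let $\omega_i$ be the configuration in $K_i$. Let $A_i\subset K_i$ be a function of $\omega_i$ such that $\PP(a\nlr T\,|\,\omega_i)\leq\delta$ for all $a\in A_i$. For an integer $l\geq1$, let $E$ be the event that $O\nlr T$ and that $O\lr A_i$ for at least $l$ indices $i$. Then
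$$
\PP(E)\;\leq\;2\sqrt\delta+2\Bigl(\frac{1+\ln n}{l}\Bigr)^{1/4}\;.
$$
\end{lemma}

\pro Assume $\PP(E)>0$. For a set $J$ of indices, call a vertex $v$ {\it $J$-reliable} if $\PP(v\nlr T\,|\,\omega_j,\,j\in J)\leq\sqrt\delta$. Let $E_J$ be the event that $O$ is connected to a $J$-reliable vertex but not to $T$. Lemma~\ref{lem-glue}, applied conditionally, gives $\PP(E_J)\leq\sqrt\delta$.

Now let $J$ contain each index with probability $\sigma$, independently of each other and of the configuration. On $E$, choose by a fixed rule a set $I$ of exactly $l$ indices, and vertices $a_i\in A_i$, $i\in I$, connected to $O$. Let $\iota$ be uniform in $I$, independently of $J$. Put $a=a_\iota$ and $J'=J\cup\{\iota\}$.

Given the configuration, the law of $J'$ has density $|J\cap I|/(\sigma l)$ with respect to the law of $J$. This density has variance at most $1/(\sigma l)$. Hence
\begin{equation}\label{eq-rel}
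\PP(E,\ a\text{ is $J'$-reliable})\;\leq\;\sqrt\delta+(\sigma l)^{-1/2}\;.
\end{equation}

Let $\PP^*=\PP(\,\cdot\,|E)$ and $Y=(a,\omega_\iota)$; note that $a$ determines $\iota$. Under $\PP^*$, given $Y=(v,\eta)$ with $v\in K_i$, the law of $(\omega_j)_{j\neq i}$ has density at most
$$
\frac{\PP(\omega_i=\eta)}{\PP(E)\;\PP^*(Y=(v,\eta))}
$$
with respect to the original product law. Its relative entropy is at most the logarithm of this bound. The numerators sum to $n$ over all pairs $(v,\eta)$. So by Jensen's inequality the average of this relative entropy over $Y$ is at most $\ln(n/\PP(E))$.

Keeping only the coordinates in $J\setminus\{\iota\}$ multiplies the relative entropy by at most $\sigma$, on average over $J$. This is a form of Shearer's inequality. Indeed, in the chain rule for the retained coordinates, the term of index $j$ is present with probability $\sigma$, and by convexity it is at most the term of index $j$ in the full chain rule. By Pinsker's inequality, replacing the retained coordinates by fresh independent ones changes their joint law with $(Y,J)$ by at most $(\sigma\ln(n/\PP(E)))^{1/2}$ in total variation.

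After this replacement, Markov's inequality and the hypothesis on $A_\iota$ show that $a$ fails to be $J'$-reliable with probability at most $\sqrt\delta$. Since $x^2\ln(n/x)\leq1+\ln n$ on $(0,1]$, we get
$$
\PP(E,\ a\text{ is not $J'$-reliable})\;\leq\;\sqrt\delta+\bigl(\sigma(1+\ln n)\bigr)^{1/2}\;.
$$
Add this to (\ref{eq-rel}) and take $\sigma=(l(1+\ln n))^{-1/2}$.
\finpro

\subsection{Scales and seeds}\label{sec-seeds}

A {\it cone} is one of the $G=d2^d$ sets $\{v\in\RR^d:|v_i|=|v|_\infty,\ \epsilon_jv_j\geq0\ \forall j\}$, with $1\leq i\leq d$ and $\epsilon\in\{\pm1\}^d$. The symmetries of the model permute the cones transitively. If $v$ and $-x$ lie in the same cone, then $x\cdot v\leq-|x|\,|v|_\infty/\sqrt d$. Expanding $|x+v|^2$ then gives
\begin{equation}\label{eq-cone}
|x+v|\;\leq\;|x|-\frac{|v|_\infty}{2\sqrt d}\qquad\text{provided that }|x|\geq d^{3/2}|v|_\infty\;.
\end{equation}

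We fix the constants
$$
\varepsilon=10^{-100},\qquad\sqrt\delta=\frac{\varepsilon^2}{3600\,d^3}\,,\qquad\delta_0=\frac12\Bigl(\frac{\delta}{4G}\Bigr)^G,\qquad g=2G+1\;,
$$
and put $M=Q^{g+4}$. Let $\Cc_r(y)$ be the set of base vertices connected to $y$ in $y+\La_r$. Let $\mm(r)$ be the largest integer with $\PP(|\Cc_r(0)|\geq\mm(r))\geq Q^{-g}/8$. It is nondecreasing in $r$, and $1\leq\mm(r)\leq(2r+1)^d$.

Put $r_j=(3M)^j$ and $j_0=\lceil42d\,\delta_0^{-1}\ln Q\rceil$. We choose $C_1$ so that $L\geq r_{j_0+21d}$, and assume from now on that $\pi(L)\geq1/Q$. Consider the indices $1\leq j\leq j_0$. Since $\mm(r_{j_0+1})\leq(3M)^{2dj_0}$, at most $j_0/4$ of them satisfy $\mm(r_{j+1})>(3M)^{8d}\mm(r_j)$. Since $\sum_j\ln(\pi(r_j)/\pi(r_{j+21d}))\leq21d\ln Q$, at most $j_0/2$ of them satisfy $\pi(r_{j+21d})<(1-\delta_0)\pi(r_j)$. Fix an index $j$ with neither property, and set
$$
t=r_j\;,\qquad s=Mt\;,\qquad N=M^{20d}\,t\;,\qquad\varrho=3d^2N\;.
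$$
Then $k\leq t$, $100\varrho\leq L$, and
\begin{equation}\label{eq-scales}
\mm(3s)\;\leq\;(3M)^{8d}\,\mm(t)\;,\qquad\pi(5\varrho)\;\geq\;(1-\delta_0)\,\pi(t)\;.
\end{equation}

For a cone $\Gamma$, let $H_y(\Gamma,r)$ be the event that $y\lr y+(\Gamma\setminus\La_r)$ in $y+\La_{r+k}$. In the rest of this section, a {\it cube} is a lattice translate of $\La_{3t}$. A base vertex $y$ of a cube $K$ is a {\it seed} of $K$ if
$$
\PP\bigl(H_y(\Gamma,r)\,\big|\,\Ff_K\bigr)\;\geq\;1-\delta\qquad\text{for every cone $\Gamma$ and for }r\in\{N,5\varrho\}\;.
$$
This is a property of the configuration in $K$, and seeds are open. A {\it random grid} is the periodic partition of $\ZZ^d$ into cubes, shifted uniformly and independently of the configuration. Given a grid, a seed means a seed of one of its cubes.

\begin{lemma}\label{lem-seed}
In a random grid, the origin is a seed with probability at least $Q^{-g}$.
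\end{lemma}

\pro Let $\Ff=\Ff_{\La_{2t}}$ and $r\in\{N,5\varrho\}$. The event $\{0\lr\La_t^c\}$ belongs to $\Ff$. By (\ref{eq-scales}) and Markov's inequality, $\PP(0\nlr\La_r^c|\Ff)\leq2\delta_0$ with probability at least $\pi(t)/2\geq1/(2Q)$. In that case Harris' inequality gives $\prod_\Gamma\PP(H_0(\Gamma,r)^c|\Ff)\leq2\delta_0$, so one factor is at most $\delta/(4G)$.

By symmetry, each of the $2G$ increasing events $\{\PP(H_0(\Gamma,r)^c|\Ff)\leq\delta/(4G)\}$ has probability at least $1/(2GQ)$. They all occur with probability at least $(2GQ)^{-2G}$. Independently, the cube $K$ of the origin contains $\La_{2t}$ with probability at least $3^{-d}$. Given all this, Markov's inequality shows that the origin is a seed of $K$ with probability at least $1/2$.
\finpro

The next lemma says that a long cluster carries mass away from its starting point.

\begin{lemma}\label{lem-mass}
One has $\PP\bigl(0\lr\La_s^c,\ |\Cc_s(0)\setminus\La_{14dt}|<\mm(t)/2\bigr)\leq2e^{-Q^2/6}$.
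\end{lemma}

\pro Color each base vertex green with probability $1/\mm(t)$, independently. Colors can be represented by pendant vertices, so Lemma~\ref{lem-glue} applies with the green vertices of a region as target.

The set $\La_s\setminus\La_{14dt}$ contains at least $M/6$ disjoint annuli $\La_{r+5t}\setminus\La_r$. In one of them, let $A=\La_{r+3t}\setminus\La_{r+2t}$. By the definition of $\mm(t)$, each vertex of $A$ is connected within the annulus to a green vertex with probability at least $Q^{-1}(Q^{-g}/8)(1-e^{-1})\geq Q^{-g-2}$.

Condition on the states and colors in $\La_r$, and apply Lemma~\ref{lem-glue} in $\La_{r+5t}$. The probability that, in this box, the origin is connected to $A$ but to no green vertex of the annulus is at most $1-Q^{-g-2}$. Multiplying over the annuli,
$$
\PP\bigl(0\lr\La_s^c,\ \Cc_s(0)\setminus\La_{14dt}\text{ has no green vertex}\bigr)\;\leq\;e^{-Q^2/6}\;.
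$$
A given set of fewer than $\mm(t)/2$ vertices has no green vertex with probability at least $1/2$. The claim follows.
\finpro

\begin{lemma}\label{lem-reach}
Let $\eta=M^{-9d}$, let $v=(x,m)$ be a vertex and let $\Gamma$ be a cone. In a random grid, with probability at least $\eta$, the vertex $v$ is connected in $x+\La_{2s}$ to a seed $y\in x+\Gamma$ with $14dt<|y-x|_\infty\leq s$.
\end{lemma}

\pro Call a seed $y$ {\it fine} if
$$
|\Cc_{3s}(y)|\;\leq\;\mm(3s)\qquad\text{and}\qquad|\Cc_s(y)\setminus(y+\La_{14dt})|\;\geq\;\mm(t)/2\;.
$$
By Lemma~\ref{lem-seed}, the origin is a seed connected to $\La_s^c$ with probability at least $(1-\delta)Q^{-g}$. By the definition of $\mm(3s)$ and Lemma~\ref{lem-mass}, it is a fine seed with probability at least $Q^{-g}/2$.

Let each fine seed $y$ send a unit mass to every vertex of $\Cc_s(y)\setminus(y+\La_{14dt})$. By translation invariance, the expected mass received by $x$ equals the expected mass sent by $x$, which is at least $Q^{-g}\mm(t)/4$. If $x$ receives from $y$, then everyone who sends to $x$ lies in $\Cc_{3s}(y)$. So $x$ never receives more than $\mm(3s)$. By (\ref{eq-scales}), it receives some mass with probability at least $Q^{-g}(3M)^{-8d}/4$.

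Prescribing the cone of $y-x$ costs a factor $1/G$, by symmetry. Requiring $v$ to be open costs at most a factor $1/Q$. What remains is at least $\eta$.
\finpro

\subsection{Propagation of a connection}

Let $B_r(z)$ be the closed Euclidean ball of radius $r$ around $z\in\RR^d$.

\begin{prop}\label{prop-move}
Consider the subgraph induced by a finite vertex set containing $B_{2\varrho}(z)$. Outside this ball, allow arbitrary probabilities in $[0,1]$. Let $O$ be a vertex set disjoint from the ball, and let $|z'-z|\leq N/(8\sqrt d)$. Then
$$
\PP\bigl(O\lr B_\varrho(z),\ O\nlr B_\varrho(z')\bigr)\;\leq\;3\sqrt\delta\;.
$$
\end{prop}

\pro We measure positions from $z$. Surround $B_\varrho(z)$ by $16Q\eta^{-2}$ consecutive shells
$$
\Sigma\;=\;\{x\,:\,r-3\sqrt d\,s<|x|\leq r+3\sqrt d\,s\}\;.
$$
Their total thickness is at most $N/(8\sqrt d)$. Give each shell its own independent random grid. Retain the cubes of this grid that are contained in the inner half $\Sigma\cap\{|x|\leq r\}$, and let $Z$ be the set of their seeds.

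\smallskip
\noindent{\it Step 1: one shell.} Condition on all states outside the outer sphere of $\Sigma$ and on the grids of the shells there. Delete the vertices inside the inner sphere. Let $F$ be the event that $O$ is connected within $\{|x|>r\}$ to a vertex with $r<|x|\leq r+k$. On $F$, let $V$ be the first such vertex in a fixed order.

Let $A$ be the set of vertices which, given the grid and the states in the retained cubes, are connected to $Z$ in $\Sigma$ with probability at least $\eta/2$. Fix $v=(x,m)$ with $r<|x|\leq r+k$, and apply Lemma~\ref{lem-reach} with a cone containing $-x$. By (\ref{eq-cone}), the seed $y$ found there satisfies
$$
r-\sqrt d\,s\;\leq\;|y|\;\leq\;r+k-7\sqrt d\,t\;.
$$
Its cube has diameter $6\sqrt d\,t$ and is therefore retained. Also $x+\La_{2s}\subset\Sigma$. So $v\lr Z$ in $\Sigma$ with probability at least $\eta$, and consequently $\PP(v\in A)\geq\eta/2$.

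The set $A$ is independent of $(F,V)$, so $\PP(F,\,V\in A)\geq\eta\,\PP(F)/2$. Apply Lemma~\ref{lem-glue} given the grid and the states in the retained cubes. After averaging, this yields $\PP(O\lr Z)\geq\eta^2\,\PP(F)/4$. Hence the event $F^c\cup\{O\lr Z\}$ has probability at least $\eta^2/8$.

\smallskip
\noindent{\it Step 2: all shells.} Reveal the shells from the outside inwards. By Step 1, the number of shells in which $F^c\cup\{O\lr Z\}$ occurs dominates a binomial variable of mean $2Q$. It is at least $Q$, except with probability $e^{-Q/4}$. If $O\lr B_\varrho(z)$, then $F$ occurs in every shell. So, up to an event of probability $e^{-Q/4}$, the connection $O\lr B_\varrho(z)$ implies that $O$ is connected to seeds of at least $Q$ retained cubes.

\smallskip
\noindent{\it Step 3: gluing.} Let $y$ be a seed of a retained cube $K$, and let $\Gamma$ be a cone containing $z'-y$. We have $\varrho-N\leq|y-z'|\leq\varrho+N/(4\sqrt d)$ and $y+\La_{N+k}\subset B_{2\varrho}(z)$. By (\ref{eq-cone}), the event $H_y(\Gamma,N)$ implies $y\lr B_\varrho(z')$. Thus $\PP(y\nlr B_\varrho(z')|\Ff_K)\leq\delta$.

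Given the grids, apply Lemma~\ref{lem-entropy} to the retained cubes, with $l=Q$. Here $\ln n\leq C\ln^2Q$. The probability in the statement is therefore at most $e^{-Q/4}+2\sqrt\delta+C(Q^{-1}\ln^2Q)^{1/4}\leq3\sqrt\delta$.
\finpro

\subsection{Proof of Theorem~\ref{theo-perc}(i)}

Let $\Delta=10\varrho$, $J=\lceil n/\Delta\rceil$ and $I=\lfloor W/\Delta\rfloor-2$. A {\it site} is a pair $(j,i)$ with $0\leq j\leq J$ and $|i|\leq I$. Its {\it children} are the sites $(j+1,i')$ with $|i'-i|\leq1$. Put
$$
B_{j,i}=B_\varrho\bigl((j+\tfrac12)\Delta e_1+i\Delta e_2\bigr)\;,\qquad D_{j,i}=T(\Delta,2\Delta)+j\Delta e_1+i\Delta e_2\;.
$$
Let $O=(-k,0]\times[-W,W]^{d-1}$, and declare its vertices open. Set $U_j=O\cup T(j\Delta,W)$ and $\Ff_j=\Ff_{U_j}$. Following \cite{KN}, we keep track of conditional connection probabilities. The site $(j,i)$ is {\it active} if
$$
\PP\bigl(O\lr B_{j,i}\text{ in }U_j\cup D_{j,i}\,\big|\,\Ff_j\bigr)\;\geq\;1-\varepsilon\;.
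$$
If a site of column $J$ is active, then $O$ is connected in $U_J$ to $\{x_1>J\Delta-k\}$, and $T(n,W)$ has a crossing.

All sites of column $0$ are active. To see this, choose $M$ disjoint cubes in $B_{0,i}\cap\{x_1\leq9\varrho/2\}$. By Lemma~\ref{lem-seed} and independence, at least $Q$ of them contain a seed, except with probability $\delta$. For such a seed $y$ and a cone $\Gamma$ containing $-e_1$, the event $H_y(\Gamma,5\varrho)$ implies $y\lr O$ in $O\cup D_{0,i}$. Lemma~\ref{lem-entropy}, with source $B_{0,i}$ and target $O$, now bounds the probability of disconnection by $\delta+3\sqrt\delta\leq\varepsilon$.

Let $(j,i)$ be active and let $(j+1,i')$ be a child. Put
$$
\phi_{i'}\;=\;\PP\bigl(O\nlr B_{j+1,i'}\text{ in }U_j\cup D_{j,i}\cup D_{j+1,i'}\,\big|\,\Ff_{j+1}\bigr)\;.
$$
The child is active if $\phi_{i'}\leq\varepsilon$. Call a site {\it bad} if it is active and $\phi_{i'}>\varepsilon$ for one of its children.

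The centers of $B_{j,i}$ and $B_{j+1,i'}$ are joined by at most $400d^3$ collinear steps of length at most $N/(8\sqrt d)$. The balls of radius $2\varrho$ along the way lie in $D_{j,i}\cup D_{j+1,i'}$. Applying Proposition~\ref{prop-move} to each step, conditionally on $\Ff_j$, gives
$$
\EE\bigl(\phi_{i'}\;{\bf 1}\{O\lr B_{j,i}\text{ in }U_j\cup D_{j,i}\}\,\big|\,\Ff_j\bigr)\;\leq\;1200\,d^3\sqrt\delta\;=\;\varepsilon^2/3\;.
$$
By Markov's inequality, $(j,i)$ is bad with probability at most $2\varepsilon$ given $\Ff_j$. Moreover, given $\Ff_j$, this event depends only on the states in $D_{j,i}$. These boxes are disjoint for indices $i$ at distance at least $5$. Hence any $q$ given sites are all bad with probability at most $(2\varepsilon)^{q/5}$.

The contour argument of Appendix~\ref{app-contour} now shows that column $J$ has no active site with probability at most $Je^{-(2I+1)}$. Since $W\geq L\geq10\Delta$, this is at most $ne^{-W/L}$.
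\finpro

\subsection{Proof of Theorem~\ref{theo-perc}(ii)}

We first use a reflection argument, as in \cite{Ce}, to show that
\begin{equation}\label{eq-twopoint}
\PP(v\lr v'\text{ in }\La_{2W})\;\geq\;W^{-16d^2}\qquad\text{for all vertices }v,v'\in\La_W\;.
\end{equation}
The box $\La_W$ has at most $W^{2d}$ vertices. Let $0\leq j\leq W$ and $r=\lfloor j/2\rfloor$. Since $\pi(r)\geq1/Q$, there is a base vertex $z\in\La_{r+k}\setminus\La_r$ with $\PP(0\lr z\text{ in }\La_{r+k})\geq Q^{-2}W^{-2d}$. By symmetry we may assume $z_1>r$.

Reflect in the hyperplane $\{x_1=z_1\}$ and use Harris' inequality. This connects $0$ to $2z_1e_1$, from which $je_1$ is at most two steps away. So with probability at least $W^{-7d}$ the vertices $0$ and $je_1$ are connected in $\La_W\cup(\La_W+je_1)$. Concatenating at most $2d$ such connections along the coordinate directions, through the origin, gives (\ref{eq-twopoint}).

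Now fix two vertices $v,v'$ of $T(k,W)$. For $1\leq j\leq n/(6W)$, let $E_j$ be the event that, within $T(6Wj,2W)$, both are connected to $\La_W+(6j-3)We_1$ but not to each other. Condition on the states in $\{x_1\leq6W(j-1)\}$. If $E_j$ has conditional probability above $1/2$, then each of $v,v'$ is connected to some fixed vertex of that box with probability at least $W^{-2d}/2$. By Harris' inequality and (\ref{eq-twopoint}), they are then connected to each other in $T(6Wj,2W)$ with probability at least $W^{-20d^2}$.

So in all cases $E_j$ has conditional probability at most $1-W^{-20d^2}$. Two crossings that start at $v,v'$ and are not connected in $T(n,2W)$ force all the $E_j$. Summing over $v,v'$, the probability of failure is at most $W^{4d}\exp(-W^{d^2-1}/7)\leq e^{-W}$.
\finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on the diffusion matrix}\label{sec-bounds}

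We prove the two parts of Theorem~\ref{theo-Mott} together and refer to them as cases (i) and (ii). Put $\zeta=\beta^\gamma$, so that $\zeta^d(\zeta/\beta)^{1+\alpha}=1$. In case (i) the mesh $h$ is small and fixed. In case (ii) we take $h=1/\zeta$.

Set $b=h\zeta$. The {\it box} of $z\in\ZZ^d$ is $b(z+[0,1)^d)$. A point $x\in\hat\xi$ {\it occupies} $(z,m)$ if it lies in this box and $\beta E_x\in[bm,b(m+1))$. By (\ref{eq-round}), if $x$ and $x'$ occupy $(z,m)$ and $(z',m')$, then
\begin{equation}\label{eq-cost}
\bigl|\,\vartheta(x,x')-b\,(|z-z'|+u(m,m'))\,\bigr|\;\leq\;(\sqrt d+3)\,b\;.
\end{equation}

In case (i), consider a box with $(\lambda+o(1))b^d$ points. By (\ref{eq-nu}) and Poisson approximation, its occupation variables for $2|m|\leq k$ converge in law to independent Bernoulli variables with parameters $1-\exp(-\lambda h^d\mu_m)$.

In case (ii), all occupation variables are independent. For $|m|=O(\zeta)$, their parameters lie between those for the intensities $\rho(1\pm C/\zeta)$, because $(\zeta/\beta)^{(1+\alpha)/d}=1/\zeta$.

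\subsection{The lower bound}\label{sec-lower}

\begin{lemma}\label{lem-path}
Let $\xi$ be defined on a probability space with a measure preserving map $\tau$ such that $\xi\circ\tau=S_w\xi$, and let $A$ be a $\tau$-invariant event. Let $X_0$ be an integrable random point of $\hat\xi$, and $X_1=w+X_0\circ\tau$. On $A$, let ${\sf P}$ be a self-avoiding path in $\hat\xi$ from $X_0$ to $X_1$. Then
$$
\PP(A)^2\,(a\cdot w)^2\;\leq\;C\,(a\cdot Da)\;\EE\Bigl({\bf 1}_A\sum_{(x,y)\in{\sf P}}(1+|x|)^{d+1}\,e^{\vartheta(x,y)}\Bigr)\;,
$$
where $C$ depends only on $d$ and $\rho$.
\end{lemma}

\pro For bounded $f$, put $U(x)=a\cdot x+f(S_x\xi)$. By invariance, $\EE({\bf 1}_A(U(X_1)-U(X_0)))=\PP(A)\,a\cdot w$. Expand the difference along ${\sf P}$ and use the Cauchy--Schwarz inequality. One factor is the expectation in the statement. The other is at most
$$
\EE\sum_{x,y\in\hat\xi}(1+|x|)^{-d-1}\,c_{x,y}\,(U(y)-U(x))^2\;.
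$$
By Campbell's formula, this is a constant times the functional in (\ref{eq-var}).
\finpro

We construct such a path with $w$ parallel to $e_1$. The event $A$ is the whole space here; a smaller one is used in Example~\ref{ex-Delone}.

\medskip
\noindent{\it Step 1: coupling.} In case (i) assume (L$_\lambda$), fix $\lambda'<\lambda$, and call a box {\it full} if it has at least $\lambda b^d$ points. In case (ii) put $\lambda=\rho$ and $\lambda'=\rho(1-C/\zeta)$, and call every box full.

For large $\beta$, the occupation variables of a full box dominate those of ${\sf M}(\lambda',h,k_+)$. In case (i) this holds given $\hat\xi$: the set $\{0,1\}^\Mm$ is fixed and finite, and every nontrivial increasing event is strictly more likely at $\lambda$ than at $\lambda'$. Using independent extra randomness in each box, we obtain a configuration $\omega$ with law ${\sf M}(\lambda',h,k_+)$ whose open vertices in full boxes are occupied. The joint law is invariant under $b\ZZ^d$.

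Let $W=\lceil\beta L_h\rceil$, $n=W^{21d^2}$ and $w=nbe_1$. In both cases
\begin{equation}\label{eq-w}
\beta^4\;\leq\;|w|\;\leq\;\exp(C\ln^2\beta)\;.
\end{equation}
Let $\Gg$ be the event that $\omega$ satisfies the conclusion of Proposition~\ref{prop-link}(ii) and that all boxes of $T(2n,2W)$ are full. By (L$_\lambda$) in case (i), by (\ref{eq-w}), and because $\gamma<1$, the probability $\PP(\Gg^c)$ is superexponentially small in $\zeta$.

\medskip
\noindent{\it Step 2: the endpoints.} Suppose that all boxes of $T(n,W)$ are full and that $\omega$ has a crossing of this tube. Then let $X_0$ be a point occupying a vertex of a crossing. Otherwise, consider the paths in $\hat\xi\cap C_{|w|}$ of diameter at least $\beta^3$, and take $X_0$ on one whose largest cost is minimal. If there is no such path, let $X_0$ be the point closest to the origin. Ties are broken by a fixed rule, and $X_1$ is defined by the same rule translated by $w$.

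By (\ref{eq-cost}), on $\Gg$ the two points are joined in $C_{10|w|}$ by a path with costs at most
$$
S_0\;=\;(\kappa(\lambda')+Ch)\,\zeta\;,
$$
where $C$ does not depend on $h$.

\medskip
\noindent{\it Step 3: a substitute path on $\Gg^c$.} Fix a large constant $K$. Let $R$ be the smallest integer $R\geq K\zeta$ such that every cube $R(z+[0,1)^d)$ meeting $C_{10|w|}$ has at least $\lambda R^d/2$ points. In both cases (L$_{\lambda/2}$) holds. Together with (\ref{eq-w}), it shows that $\PP(R>j)$ is superexponentially small in $j\geq K\zeta$. Hence for each fixed $\theta>0$ and large $\beta$,
\begin{equation}\label{eq-R}
\EE(e^{\theta R})\;\leq\;2\,e^{\theta(K\zeta+1)}\;.
\end{equation}
One can always join $X_0$ to $X_1$ by taking one point in each $R$-cube along a segment. This path has at most $C|w|$ steps, stays within distance $C(|w|+R)$ of the origin, and has costs at most $CR+4\beta$. If $R>\beta$, these costs are $O(R)$.

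Suppose now that $R\leq\beta$. Call an $R$-cube meeting $C_{10|w|}$ {\it vacant} if it has no point with $\beta|E_x|\leq\zeta$. Given $\hat\xi$, these cubes are vacant independently, each with probability at most $\exp(-cK^d)$. Call cubes $*$-adjacent if their closures meet. For $K$ large, counting lattice animals shows that, except with conditional probability $e^{-16\beta}$, every $*$-connected set of vacant cubes has at most $\beta^{3/2}$ elements, and so has diameter $O(\beta^{5/2})$. Assume this event.

The exterior $*$-boundary of a finite $*$-connected subset of $\ZZ^d$ is connected \cite{Ti}. One can therefore go around each vacant cluster. It follows that the cubes in $C_{6|w|}$ which are neither vacant nor enclosed by a vacant cluster are all joined by chains of non-vacant cubes in $C_{7|w|}$. Moreover, every curve in $C_{5|w|}$ of diameter at least $\beta^3$ passes within distance $CR$ of one of these cubes.

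A chain of non-vacant cubes carries a path with costs $O(R)$. In particular $C_{|w|}$ and $C_{|w|}+w$ contain such paths of diameter at least $\beta^3$. So, whichever rule of Step 2 applies, each of $X_0$ and $X_1$ lies on a path in $C_{5|w|}$ of diameter at least $\beta^3$ and with costs $O(R)$. The points of these two paths satisfy $\beta|E_x|=O(R)$. Hence both paths can be linked to the chains above by jumps of cost $O(R)$.

In all cases we have joined $X_0$ to $X_1$ by a path whose largest cost $S$ satisfies $\EE(e^{4S}|\hat\xi)\leq e^{CR}$. By (\ref{eq-R}), $\EE(e^{4S})\leq e^{C\zeta}$.

\medskip
\noindent{\it Step 4: conclusion.} Erase the loops of the path. The sum of $(1+|x|)^{d+1}$ along it is at most
$$
Y\;=\;C\,(|w|+R)^{d+1}\,\bigl(|w|+\hat\xi(C_{10|w|})\bigr)\;.
$$
By H\"older's inequality, $\rho_3<\infty$ and (\ref{eq-R}), we have $\|Y\|_2\leq C|w|^{2d+1}$. The expectation in Lemma~\ref{lem-path} is thus at most
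$$
\|Y\|_2\,\Bigl(e^{S_0}+\EE(e^{4S})^{1/4}\,\PP(\Gg^c)^{1/4}\Bigr)\;\leq\;C\,|w|^{2d+1}\,e^{S_0}\;.
$$
The same construction works along every coordinate axis. Therefore
$$
D\;\geq\;c\,|w|^{1-2d}\,e^{-S_0}\,{\bf 1}_d\;.
$$
In case (ii), $S_0=\kappa(\rho)\zeta+O(1)$, and (\ref{eq-w}) gives the lower bound in (\ref{eq-prefactor}). In case (i), let $\beta\to\infty$, then $h\to0$ and $\lambda'\to\lambda$.
\finpro

\subsection{The upper bound}

As in \cite{FM,Fa2}, we use a test function that is adapted to the clusters of cheap jumps. In case (i) assume (U$_\lambda$). In case (ii) put $\lambda=\rho(1+C/\zeta)$. Let $k=k_-$ and
$$
S\;=\;(k-\sqrt d-3)\,b\;=\;(\kappa(\lambda)-O(h))\,\zeta\;.
$$
Join two points if the cost between them is at most $S$. By (\ref{eq-cost}), joined points occupy equal or adjacent vertices.

Fix $M\geq S$. If the cluster of the origin has diameter at most $M$, set $f(\xi)=a\cdot y$, where $y$ is its lexicographically first point. Otherwise set $f(\xi)=0$. In (\ref{eq-var}), jumps inside a cluster of diameter at most $M$ contribute nothing. Let $B$ be the event that some point of $C_1$ has a cluster of diameter greater than $M$. For $|a|=1$,
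\begin{align}
(a\cdot Da)\;&\leq\;\EE_{\Pp_0}\sum_{x\in\hat\xi}\min(e^{-S},e^{-|x|})\,(|x|+2M)^2\;+\;\frac{S^2}{\rho}\,\EE\bigl(\hat\xi(C_{2S+1})^2\,{\bf 1}_B\bigr)\nonumber\\
&\leq\;C\,M^{2d+2}\,\bigl(e^{-S}+\PP(B)^{1/3}\bigr)\;.\label{eq-upper}
\end{align}
Here we used that the Palm expectation of the number of points in a unit cube is uniformly bounded, and H\"older's inequality with $\rho_3<\infty$. It remains to choose $M$ so that $\PP(B)\leq e^{-3S}$.

In case (ii), Proposition~\ref{prop-link}(i) allows $M=C\zeta L_h\leq\exp(C\ln^2\beta)$. Since $S=\kappa(\rho)\zeta+O(1)$, this gives the upper bound in (\ref{eq-prefactor}).

In case (i), call a box {\it crowded} if it has more than $\lambda b^d$ points. In each box make a list of $\lfloor\lambda b^d\rfloor$ energies: use those of its points, in lexicographic order, and add independent ones if necessary. Let $\omega$ be the occupation field of these lists. It is independent from box to box, and it converges in law to ${\sf M}(\lambda,h,k)$, vertices with $\mu_m=0$ being closed in the limit. Every occupied vertex of an uncrowded box is open in $\omega$.

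Given $\delta>0$, Proposition~\ref{prop-link}(i) provides a fixed integer $r\geq k$ such that, for large $\beta$, the event $\La_r\lr\La_{3r}^c$ has probability at most $\delta$ under $\omega$. Call the block $\La_r+2rj$, $j\in\ZZ^d$, {\it crossed} if the corresponding translate of this event occurs. Call it {\it dense} if the box of some $z\in\La_{4r}+2rj$ is crowded.

Put $q=2\cdot5^d\lceil\zeta\rceil$ and $M=Crbq$. On $B$, there is a self-avoiding $*$-path of $q$ blocks from the origin, each of them crossed or dense. At least $2\lceil\zeta\rceil$ of them have pairwise disjoint enlargements $\La_{4r}+2rj$. Among these, $\lceil\zeta\rceil$ are crossed or $\lceil\zeta\rceil$ are dense. In the latter case there are $\lceil\zeta\rceil\geq b$ distinct crowded boxes. Hence
$$
\PP(B)\;\leq\;(2\cdot3^d)^q\,\bigl(\delta^{\zeta}+(9r)^{d\lceil\zeta\rceil}\,\varepsilon_b\bigr)\;,
$$
where $\varepsilon_b$ is superexponentially small in $b=h\zeta$, by (U$_\lambda$). For $\delta$ small and $\beta$ large, this is at most $e^{-3S}$. As $M=O(\zeta^2)$, we conclude from (\ref{eq-upper}) by letting $\beta\to\infty$ and then $h\to0$. This completes the proof of Theorem~\ref{theo-Mott}.
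\finpro

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The role of the hypotheses}\label{sec-examples}

The first example shows that ``superexponentially'' cannot be weakened to ``exponentially'' in (L$_\lambda$). The mechanism is the one-dimensional one of \cite{CF}.

\begin{ex}
{\rm Let $\hat\xi=\Pi\times(\ZZ^{d-1}+V)$, where $\Pi$ is a Poisson process on $\RR$ of intensity $\rho=1/10$ and $V$ is independent and uniform in the unit cube. This process is stationary and ergodic, and all its moments are finite. For each $\varepsilon>0$, the probability $\hat\Pp(|\hat\xi(C_N)-\rho N^d|>\varepsilon N^d)$ decays exponentially in $N$. Nevertheless $(e_1\cdot De_1)=0$ for every $\beta$.

To see this, cut $\Pi$ into finite pieces at all gaps longer than $r\geq1$. Let $f$ be the leftmost point of the piece of the origin. The number of gaps to its left in this piece is geometric, so $\|f\|_4\leq Cre^{\rho r}$. By truncation and dominated convergence, $f$ may be used in (\ref{eq-var}). The term $x_1+f(S_x\xi)-f(\xi)$ vanishes unless $|x|>r$. By the symmetry of the Palm distribution \cite[Lemma 1(i)]{FSS},
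$$
(e_1\cdot De_1)\;\leq\;3e^{-r/2}\;\EE_{\Pp_0}\sum_{x\in\hat\xi}e^{-|x|/2}\,\bigl(|x|^2+2f(\xi)^2\bigr)\;\leq\;C\,r^2\,e^{-3r/10}\;.
$$
Now let $r\to\infty$.}
\end{ex}

The second example shows that (\ref{eq-Mott}) can fail under deterministic two-sided bounds on the density.

\begin{ex}\label{ex-Delone}
{\rm Divide the first axis, in a stationary way, into half-open intervals with independent integer lengths $T$, where $\PP(T\geq j)=j^{-2}$. Above consecutive intervals place alternately the points of $\ZZ^d$ and those of $\ZZ^{d-1}\times\frac12\ZZ$. Shift the result uniformly in the unit cube. This is an ergodic Delone set with $\rho=3/2$, and (U$_\lambda$) holds for all $\lambda>2$.

Run the argument of Section~\ref{sec-lower} with $\lambda<2$ and $w$ parallel to $e_2$. Take for $A$ the event that the slab $\{|x_1|\leq10|w|\}$ lies in a single layer of density $2$. This event is invariant under translation by $w$, and $\PP(A)\geq c/|w|$. On $A$ all relevant boxes are full and $R=\lceil K\zeta\rceil$, so (L$_\lambda$) is not needed. Lemma~\ref{lem-path} gives the same bound as before, up to the factor $\PP(A)^2$. Hence $\beta^{-\gamma}\ln(e_2\cdot De_2)\to-\kappa(2)$, which differs from $-\kappa(\rho)$.}
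\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

\section{The contour estimate}\label{app-contour}

We complete the proof of Theorem~\ref{theo-perc}(i) by the usual contour argument for oriented percolation \cite{Du}. Recall that column $0$ is active, and that an active site with an inactive child is bad.

Represent the sites by unit squares. If column $J$ has no active site, then there is a self-avoiding path along the sides of the squares, from the bottom to the top, which at each step has an active square on its left and an inactive one on its right. Let it have $l\geq2I+1$ steps, of which $l'$ go upwards.

The square to the left of an upward step is bad. Two consecutive horizontal steps also produce a bad square, namely the one with smaller $j$ among the two active squares along them. A square arises from at most two such pairs. There are at most $2l'$ vertical steps, and so at least $l-4l'$ such pairs. Since $\max(l',l-4l')\geq l/5$, the path determines at least $l/10$ bad sites.

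There are at most $J3^l$ paths of length $l$. The probability in question is therefore at most
$$
J\sum_{l\geq2I+1}3^l\,(2\varepsilon)^{l/50}\;\leq\;J\,e^{-(2I+1)}\;.
$$

\section{Mixing implies the density hypotheses}\label{app-mixing}

Hypothesis (H2) of \cite{FSS}, applied to the cubes $C_N\subset C_{2N}$, implies the following. Conditioning on the configuration outside $C_{2N}$ changes the probability of any event in $C_N$ by at most a deterministic amount, which tends to $0$ as $N\to\infty$. We show that an ergodic process with this property satisfies (L$_\lambda$) for all $\lambda<\rho$ and (U$_\lambda$) for all $\lambda>\rho$.

Fix $\varepsilon>0$, and call a cube {\it atypical} if its density of points differs from $\rho$ by more than $\varepsilon$. By the ergodic theorem, $C_N$ is atypical with probability at most $\delta_N\to0$, even conditionally on the outside of $C_{2N}$. Among $q$ cubes $C_N+Nz$, at least $2^{-d}q$ have indices in the same class modulo $2$. Hence all $q$ are atypical with probability at most $\delta_N^{2^{-d}q}$. Taking $q\geq N$ gives (U$_{\rho+\varepsilon}$).

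Next fix $N_0$ with $2\,\delta_{N_0}^{2^{-d}\varepsilon}\leq e^{-1}$. The cube $C_N$ contains a grid of $q=\lfloor N/N_0\rfloor^d$ cubes of side $N_0$. At least $\varepsilon q$ of them are atypical with probability at most $2^q\delta_{N_0}^{2^{-d}\varepsilon q}\leq e^{-q}$. As $d\geq2$, this gives (L$_\lambda$) for every $\lambda<(1-\varepsilon)(\rho-\varepsilon)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AHL} V. Ambegaokar, B. I. Halperin, J. S. Langer, {\it Hopping conductivity in disordered systems}, Phys. Rev. B {\bf 4} (1971), 2612--2620.

\bibitem{BR} A. Blanc-Renaudie, {\it Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$}, arXiv:2610.10502.

\bibitem{CF} P. Caputo, A. Faggionato, {\it Diffusivity in one-dimensional generalized Mott variable-range hopping models}, Ann. Appl. Probab. {\bf 19} (2009), 1459--1494.

\bibitem{Ce} R. Cerf, {\it A lower bound on the two-arms exponent for critical percolation on the lattice}, Ann. Probab. {\bf 43} (2015), 2458--2480.

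\bibitem{DKT} H. Duminil-Copin, G. Kozma, V. Tassion, {\it Upper bounds on the percolation correlation length}, in: In and Out of Equilibrium 3, Birkh\"auser, 2021.

\bibitem{DT} H. Duminil-Copin, V. Tassion, {\it A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Commun. Math. Phys. {\bf 343} (2016), 725--745.

\bibitem{Du} R. Durrett, {\it Oriented percolation in two dimensions}, Ann. Probab. {\bf 12} (1984), 999--1040.

\bibitem{Fa1} A. Faggionato, {\it Scaling limit of the directional conductivity of random resistor networks on simple point processes}, arXiv:2108.11258.

\bibitem{Fa2} A. Faggionato, {\it Mott's law for the v.r.h. random resistor network and for Mott's random walk}, arXiv:2301.06318.

\bibitem{FH} A. Faggionato, I. Hartarsky, {\it Crossings and diffusion in Poisson driven marked random connection models}, arXiv:2507.03965.

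\bibitem{FM} A. Faggionato, P. Mathieu, {\it Mott law as upper bound for a random walk in a random environment}, Commun. Math. Phys. {\bf 281} (2008), 263--286.

\bibitem{FMi} A. Faggionato, H. A. Mimun, {\it Left-right crossings in the Miller--Abrahams random resistor network and in generalized Boolean models}, arXiv:1912.07482.

\bibitem{FSS} A. Faggionato, H. Schulz-Baldes, D. Spehner, {\it Mott law as lower bound for a random walk in a random environment}, Commun. Math. Phys. {\bf 263} (2006), 21--64.

\bibitem{Gou} J.-B. Gou\'er\'e, {\it On the proof of the Kozma--Nitzan conjecture}, arXiv:2610.30063.

\bibitem{GM} G. R. Grimmett, J. M. Marstrand, {\it The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London A {\bf 430} (1990), 439--457.

\bibitem{KN} G. Kozma, S. Nitzan, {\it A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality}, arXiv:2401.12397.

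\bibitem{Led} Leder, {\it $\theta(p_c)=0$ for Bernoulli bond percolation on $\ZZ^d$ in all dimensions $d\geq2$, in Lean 4/Mathlib}, 2026.

\bibitem{MA} A. Miller, E. Abrahams, {\it Impurity conduction at low concentrations}, Phys. Rev. {\bf 120} (1960), 745--755.

\bibitem{OAI} OpenAI, {\it Critical bond and site percolation on the cubic lattice}, preprint, 24 September 2026, {\tt github.com/openai/math}.

\bibitem{Is} {\it Polynomial one-arm decay for the critical Ising model in dimension three}, arXiv:2612.12311.

\bibitem{SE} B. I. Shklovskii, A. L. Efros, {\it Electronic Properties of Doped Semiconductors}, Springer, 1984.

\bibitem{Ti} \'A. Tim\'ar, {\it Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. {\bf 141} (2013), 475--480.

\end{thebibliography}

\end{document}
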